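\documentclass[11pt, reqno]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{bbm}
\usepackage[colorlinks]{hyperref}
\hypersetup{linkcolor=black,citecolor=blue,urlcolor=black}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\kk}{\mathbbm{k}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\Tor}{Tor}

\title[Large Regularity from a Complete Intersection]{Doubly Exponential Regularity from a Complete Intersection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
McCullough proved that an ideal generated by three forms of degree $d$, and a nondegenerate prime ideal of degree $e$, can have regularity doubly exponential in $d$ and $e$, respectively. His proof rests on Koh's version of the Mayr-Meyer ideals and on the resolutions of Rees-like algebras. We give a short proof that needs neither. We start from $(x_1^2,\ldots,x_N^2)$ and repeatedly trade $h^2$ generators for $2h$ generators of degree one higher. The resulting examples exist in every large degree, have better constants, and also have doubly exponential projective dimension.
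\end{abstract}

\maketitle

\section{Introduction}

Fix an arbitrary field $\kk$, and give $S=\kk[x_1,\ldots,x_n]$ the standard grading. A nonzero finitely generated graded $S$-module $M$ has (Castelnuovo-Mumford) regularity
\[
\reg_S(M)=\max\{j-i\mid \Tor_i^S(M,\kk)_j\neq 0\}.
\]
Write $\Phi(m,d)$ for the largest regularity of an ideal generated by $m$ forms of degree at most $d$, in any number of variables. Its finiteness was a question of Stillman \cite[Problem 3.15]{PS09}, settled by Ananyan and Hochster \cite{AH20}. When $\kk$ is algebraically closed, write $\Psi(e)$ for the largest regularity of a graded prime ideal of degree $e$ that is nondegenerate, that is, contains no linear form. Caviglia, Chardin, McCullough, Peeva, and Varbaro \cite{CCMPV19} showed that $\Psi(e)$ is finite. The Eisenbud-Goto Conjecture \cite{EG84} would have given $\Psi(e)\le e$, but McCullough and Peeva \cite{MP18} showed that no polynomial bounds $\Psi$.

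Caviglia \cite{Caviglia04} gave a quadratic lower bound for $\Phi(3,d)$, and Choe \cite{Choe22} a super-polynomial one. McCullough \cite[Theorems 2.3 and 2.5]{McC24} then proved that $\Phi(3,d)$ is $2^{2^{\Omega(d)}}$ and that $\Psi(e)$ is $2^{2^{\Omega(e)}}$. His argument is brief, but it draws on two substantial theorems. The double exponential comes from Koh's version \cite{Koh98} of the Mayr-Meyer ideals \cite{MM82}. The passage to primes uses the description in \cite{MP18} of the minimal free resolutions of Rees-like algebras and their step-by-step homogenizations.

In this note we prove both lower bounds using only textbook commutative algebra. The main observation is that $h^2$ forms of degree $d$ can be replaced by $2h$ forms of degree $d+1$ without lowering the regularity. Each such step essentially takes the square root of the number of generators. Three forms of degree $d$ can therefore encode doubly exponentially many quadrics, and it is enough to take these to be the squares of the variables. The primes then come from an ordinary Rees algebra.

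\section{Main Results}

We use the Auslander-Buchsbaum formula, the associativity formula for degrees, and the following consequence of the description of regularity and depth by local cohomology \cite[Chapter 4 and Appendix 1]{Eisenbud05}. If $R=S[y_1,\ldots,y_h]$ is standard graded and $M$ is a graded $R$-module that is finitely generated over $S$, then $M$ has the same regularity and the same depth over $R$ as over $S$.

Our first proposition stores the generators of an ideal as coefficients of other polynomials. The device is not new. The case of two new variables and one polynomial is essentially \cite[Proposition 2.1]{McC24}, which builds on \cite[Proposition 5.1]{Choe22} and \cite[Proposition 7.1]{CCMPV19}, and our proof is the same direct summand argument. Ideals of this shape whose coefficients are variables were introduced in \cite{McC11}, and nested versions appear in \cite{BMNSSS11}. What we add is the iteration in Theorem~\ref{three}.

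\begin{prop}\label{store}
Let $R=S[y_1,\ldots,y_h]$ and $Q=(y_1^s,\ldots,y_h^s)$, where $s\ge1$. Let $F_1,\ldots,F_\ell\in R$ be forms that are also homogeneous in $y_1,\ldots,y_h$. View them as polynomials in the $y_i$ over $S$, and let $I\subseteq S$ be generated by their coefficients at the monomials $y^\alpha\notin Q$. If $I$ is nonzero and proper, then $J=Q+(F_1,\ldots,F_\ell)$ satisfies
\[
\reg(J)\ge\reg(I)+h(s-1)\qquad\text{and}\qquad \pd(R/J)\ge\pd(S/I)+h.
\]
\end{prop}

\begin{proof}
The $S$-module $R/J$ is finitely generated, and it is the direct sum of its components of fixed $y$-degree. The monomials $y^\alpha\notin Q$ are the divisors of $\mu=(y_1\cdots y_h)^{s-1}$, so the component of $R/Q$ of $y$-degree $h(s-1)$ is free on $\mu$. A product $y^\beta F_j$ of this $y$-degree is congruent modulo $Q$ to $g\mu$, where $g$ is the coefficient of $\mu/y^\beta$ in $F_j$ (and $g=0$ if $y^\beta$ does not divide $\mu$). These elements $g$ generate $I$. Hence $(S/I)\mu\cong (S/I)(-h(s-1))$ is an $S$-direct summand of $R/J$. It follows that $\reg(R/J)\ge\reg(S/I)+h(s-1)$ and $\depth(R/J)\le\depth(S/I)$. The second inequality gives the claim on projective dimension by Auslander-Buchsbaum.
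\end{proof}

Say that $J\subseteq R$ \emph{dominates} $I\subseteq S$ if $\reg(J)\ge\reg(I)$ and $\pd(R/J)\ge\pd(S/I)$.

\begin{cor}\label{trade}
Let $I$ be a nonzero ideal generated by $m$ forms of degree $d\ge1$.
\begin{enumerate}
\item If $m=h^2$, then $I$ is dominated by an ideal generated by $2h$ forms of degree $d+1$.
\item If $m=8$, then $I$ is dominated by an ideal generated by three nonzero forms of degree $d+7$.
\end{enumerate}
\end{cor}

\begin{proof}
Label the generators $g_{ij}$ with $1\le i,j\le h$ in the first case, and $g_0,\ldots,g_7$ in the second. Apply Proposition~\ref{store} to
\[
\Big(y_1^{d+1},\ldots,y_h^{d+1},\ \sum_{i=1}^h g_{i1}y_i,\ \ldots,\ \sum_{i=1}^h g_{ih}y_i\Big)
\qquad\text{and}\qquad
\Big(y^{d+7},\ z^{d+7},\ \sum_{i=0}^7 g_iy^iz^{7-i}\Big). \qedhere
\]
\end{proof}

This is all that the three-generated case requires.

\begin{thm}\label{three}
Over any field and for every $d\ge 9$, there is an ideal $J$ in a standard graded polynomial ring $R$, generated by three nonzero forms of degree $d$, such that $\reg(J)$ and $\pd(R/J)$ are both at least
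\[
4\cdot 2^{2^{d-9}}.
\]
In particular, $\Phi(3,d)$ is $2^{2^{\Omega(d)}}$.
\end{thm}

\begin{proof}
Put $m_i=4\cdot2^{2^i}$, so that $m_0=8$ and $m_{i+1}=(m_i/2)^2$. Let $N=m_{d-9}$. The ideal $I=(x_1^2,\ldots,x_N^2)$ is resolved by a Koszul complex, so $\reg(I)=N+1$ and $\pd(S/I)=N$. Corollary~\ref{trade}(1) passes from $m_{i+1}$ generators to $m_i$ generators and raises their degree by one. After $d-9$ steps, we find that $I$ is dominated by an ideal generated by $8$ forms of degree $d-7$. Now apply Corollary~\ref{trade}(2).
\end{proof}

Next we pass to prime ideals. Ordinary Rees algebras were used to produce primes of large regularity in \cite{CCMPV19}. To keep the degree linear in $d$, we borrow from \cite{McC24} the idea of first making two of the three generators have bounded degree. The parameter $b$ below serves only to reach every residue class modulo $7$.

\begin{prop}\label{rees}
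Let $I=(g_0,g_1,g_2)\subseteq S$ be generated by three nonzero forms of degree $d\ge6$, and let $2\le b\le8$. The standard graded polynomial ring $T=S[y,z,u,v,w]$ contains a nondegenerate graded prime $P$ of height two with
\[
\deg(P)=7d+b+1,\qquad \reg(P)\ge\reg(I)+6,\qquad \pd(T/P)>\pd(S/I).
\]
\end{prop}

\begin{proof}
Set $R=S[y,z]$ and $D=d+b$. Reading the subscripts of the $g_i$ modulo $3$, let
\[
F=\sum_{i=0}^b g_i\,y^iz^{b-i}.
\]
This is a form of degree $D$ that is not divisible by $y$. Let $P$ be the kernel of the $R$-algebra map
\[
T\longrightarrow R[t],\qquad u\mapsto y^Dt,\quad v\mapsto y^{D-6}z^6t,\quad w\mapsto Ft.
\]
Then $P$ is prime, and it is homogeneous both for the standard grading and for the degree in $u,v,w$. It is nondegenerate because $P\cap R=0$ and $y^D$, $y^{D-6}z^6$, $F$ are linearly independent over $\kk$.

\smallskip
\noindent\emph{Regularity and projective dimension.}
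Let $J=(y^6,z^6,F)\subseteq R$. As $2\le b\le 8$, we have $y^iz^{b-i}\notin(y^6,z^6)$ for at least three consecutive values of $i$. So Proposition~\ref{store} gives $\reg(J)\ge\reg(I)+10>D$ and $\pd(R/J)\ge\pd(S/I)+2$. Define $Z$ by the exact sequence
\[
0\longrightarrow Z\longrightarrow R(-6)^2\oplus R(-D)\xrightarrow{\ (y^6,\,z^6,\,F)\ } J\longrightarrow0.
\]
Since $\reg(J)\le\max\{D,\reg(Z)-1\}$, we get $\reg(Z)\ge\reg(I)+11$. Also $\pd(Z)\ge\pd(S/I)$.

Let $P_1$ be the component of $P$ of degree one in $u,v,w$. For $a_i\in R$, the element $a_1u+a_2v+a_3w$ lies in $P_1$ exactly when $y^{D-6}(a_1y^6+a_2z^6)+a_3F=0$. As $y\nmid F$, this means that $a_3=y^{D-6}c$ with $(a_1,a_2,c)\in Z$. Thus $P_1\cong Z(5)$.

Now take a minimal bigraded $T$-free resolution of $P$. Since $P\cap R=0$, all of its basis elements have positive degree in $u,v,w$. Its component of degree one in $u,v,w$ is therefore spanned over $R$ by the basis elements of that degree, and is a minimal $R$-free resolution of $P_1$. Hence $\reg(P)\ge\reg(Z)-5\ge\reg(I)+6$ and $\pd(P)\ge\pd(Z)\ge\pd(S/I)$.

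\smallskip
\noindent\emph{Degree.}
The ideal $P$ contains $C=(G,H)$, where
\[
G=uz^6-vy^6\qquad\text{and}\qquad H=uF-wy^D.
\]
After inverting $y$, these equations solve for $v$ and $w$. So $T_y/C_y=R_y[u]$, which maps injectively to $R_y[t]$. Hence $C_y=P_y$, and $P$ has height two. A prime containing $C$ and $y$ contains $uz^6$, so it contains $\fp=(y,u)$ or $\fq=(y,z)$. Thus $C$ is a complete intersection of degree $7(D+1)$ with minimal primes $P,\fp,\fq$, and $T/C$ has length one at $P$.

At $\fp$, the elements $z,v,F$ are units. The ring $T_\fp/(G)$ is a discrete valuation ring with uniformizer $y$, and in it $H=y^6(vF/z^6-wy^{D-6})$ is $y^6$ times a unit. So the length at $\fp$ is $6$.

At $\fq$, we have $T_\fq=K[y,z]_{(y,z)}$, where $K$ is the fraction field of $S[u,v,w]$. The polynomial $G$ is irreducible in $T$, and it does not divide $F$, which does not involve $v$. By Gauss's Lemma, $G$ and $F$ are coprime binary forms over $K$, of degrees $6$ and $b$. So $K[y,z]/(G,F)$ has length $6b$ and vanishes in degrees at least $b+5$. Since $D\ge b+6$, we get $y^D\in\fq\,(G,F)T_\fq$, and Nakayama's Lemma gives $CT_\fq=(G,F)T_\fq$. So the length at $\fq$ is $6b$.

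The associativity formula now yields $\deg(P)=7(D+1)-6-6b=7d+b+1$.
\end{proof}

\begin{thm}\label{prime}
Over any field and for every $e\ge66$, there is a nondegenerate graded prime $P$ of height two and degree $e$ in a standard graded polynomial ring $T$ such that $\reg(P)$ and $\pd(T/P)$ are both at least
\[
4\cdot 2^{2^{\lfloor (e-66)/7\rfloor}}.
\]
In particular, $\Psi(e)$ is $2^{2^{\Omega(e)}}$.
\end{thm}

\begin{proof}
Write $e=7d+b+1$ with $2\le b\le 8$. Then $d-9=\lfloor(e-66)/7\rfloor\ge0$. Apply Proposition~\ref{rees} to the ideal of Theorem~\ref{three}.
\end{proof}

These two theorems contain the explicit statements of \cite[Theorems 2.3 and 2.5]{McC24}. Those call for three forms of degree $22r-2$ with regularity at least $2^{2^{r-1}}+44r-6$ when $r\ge2$, and for a nondegenerate prime of degree $396r$ with regularity at least $2^{2^{r-1}}+66r+6$ when $r\ge1$. For $d=22r-2$ and $e=396r$, both $d-9$ and $\lfloor(e-66)/7\rfloor$ are at least $10r$, and
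\[
4\cdot2^{2^{10r}}\ \ge\ 2^{2^{r-1}}+3\cdot 2^{10r}\ \ge\ 2^{2^{r-1}}+66r+6.
\]
(For the prime constructed in \cite{McC24}, the degree formula quoted there gives $704r+32$ rather than $396r$. Theorem~\ref{prime} covers both values.)

We close with two further consequences of the method. First, Koh's ideals were not needed above, but using them adds two more exponentials.

\begin{cor}
The function $\Phi(3,d)$ is $2^{2^{2^{2^{\Omega(d)}}}}$, and $\Psi(e)$ is $2^{2^{2^{2^{\Omega(e)}}}}$.
\end{cor}

\begin{proof}
Koh's theorem \cite{Koh98}, in the form used in \cite{McC24}, provides for each $r\ge2$ an ideal generated by $22r-3$ quadrics with regularity at least $2^{2^{r-1}}$. For large $d$, take $N=4\cdot 2^{2^{d-9}}$ and $r=\lfloor N/22\rfloor$, and repeat generators so that there are $N$ of them. Use this ideal in place of $(x_1^2,\ldots,x_N^2)$ in the proof of Theorem~\ref{three}, and then apply Proposition~\ref{rees}.
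\end{proof}

The second consequence concerns projective dimension. For three forms of degree $d$, Theorem~\ref{three} replaces the lower bound $(d/5)^{\Omega(d)}$ of \cite[Theorem 2.6]{McC24} by a doubly exponential one. One can instead fix the degree and let the number $m$ of generators grow. Ananyan and Hochster \cite[Conjecture 11.4]{AH20b} conjectured that the projective dimension is then at most $C_dm^d$ for a constant $C_d$; see also \cite[Section 1]{GMM26}. Since $2^{d-1}>d$ for $d\ge3$, the following shows that this bound fails for every $d\ge 3$. It does not affect the conjecture for quadrics.

\begin{cor}
For all $d,q\ge1$, there is an ideal $J$ in a standard graded polynomial ring $R$, generated by $4q$ forms of degree $d$, with $\pd(R/J)\ge4q^{2^{d-1}}$.
\end{cor}

\begin{proof}
Start from an ideal generated by $4q^{2^{d-1}}$ variables, and apply Corollary~\ref{trade}(1) with $h=2q^{2^i}$ for $i=d-2,\ldots,1,0$.
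\end{proof}

\begin{thebibliography}{99}

\bibitem{AH20}
T.~Ananyan and M.~Hochster, \emph{Small subalgebras of polynomial rings and Stillman's conjecture}, J. Amer. Math. Soc. \textbf{33} (2020), 291--309.

\bibitem{AH20b}
T.~Ananyan and M.~Hochster, \emph{Strength conditions, small subalgebras, and Stillman bounds in degree $\le4$}, Trans. Amer. Math. Soc. \textbf{373} (2020), 4757--4806.

\bibitem{BMNSSS11}
J.~Beder, J.~McCullough, L.~N\'u\~nez-Betancourt, A.~Seceleanu, B.~Snapp, and B.~Stone, \emph{Ideals with larger projective dimension and regularity}, J. Symbolic Comput. \textbf{46} (2011), 1105--1113.

\bibitem{Caviglia04}
G.~Caviglia, \emph{Koszul algebras, Castelnuovo-Mumford regularity, and generic initial ideals}, Ph.D. thesis, University of Kansas, 2004.

\bibitem{CCMPV19}
G.~Caviglia, M.~Chardin, J.~McCullough, I.~Peeva, and M.~Varbaro, \emph{Regularity of prime ideals}, Math. Z. \textbf{291} (2019), 421--435.

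\bibitem{Choe22}
J.~Choe, \emph{Castelnuovo-Mumford regularity of unprojections and the Eisenbud-Goto regularity conjecture}, arXiv:2206.06151. Numbering as cited in \cite{McC24}.

\bibitem{Eisenbud05}
D.~Eisenbud, \emph{The Geometry of Syzygies}, Graduate Texts in Mathematics 229, Springer, 2005.

\bibitem{EG84}
D.~Eisenbud and S.~Goto, \emph{Linear free resolutions and minimal multiplicity}, J. Algebra \textbf{88} (1984), 89--133.

\bibitem{GMM26}
Z.~Greif, P.~Mantero, and J.~McCullough, \emph{A linear bound on the projective dimension of height 3 quadratic ideals}, arXiv:2605.15992.

\bibitem{Koh98}
J.~Koh, \emph{Ideals generated by quadrics exhibiting double exponential degrees}, J. Algebra \textbf{200} (1998), 225--245.

\bibitem{MM82}
E.~Mayr and A.~Meyer, \emph{The complexity of the word problems for commutative semigroups and polynomial ideals}, Adv. Math. \textbf{46} (1982), 305--329.

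\bibitem{McC11}
J.~McCullough, \emph{A family of ideals with few generators in low degree and large projective dimension}, Proc. Amer. Math. Soc. \textbf{139} (2011), 2017--2023.

\bibitem{McC24}
J.~McCullough, \emph{Prime ideals and three-generated ideals with large regularity}, C. R. Math. Acad. Sci. Paris \textbf{362} (2024), 251--255. Statements and numbering are quoted from arXiv:2305.06532.

\bibitem{MP18}
J.~McCullough and I.~Peeva, \emph{Counterexamples to the Eisenbud-Goto regularity conjecture}, J. Amer. Math. Soc. \textbf{31} (2018), 473--496.

\bibitem{PS09}
I.~Peeva and M.~Stillman, \emph{Open problems on syzygies and Hilbert functions}, J. Commut. Algebra \textbf{1} (2009), 159--195.

\end{thebibliography}

\end{document}
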